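\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
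\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{Branching laws of $p$-adic groups with a boundedness property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over a $p$-adic field and $H$ an arbitrary reductive
subgroup. The multiplicity spaces of the pair are usually infinite dimensional.
We prove that they have finite length over the algebra of $H$-invariant
essentially compact distributions on $G$, in every homological degree, and that
the lengths are bounded by a constant depending only on $(G,H)$. This is the
$p$-adic counterpart of a theorem which Kitagawa proved for real groups by
holonomic $\mathcal{D}$-modules.

The bound comes from a structure theorem. Up to repetition of direct summands,
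each Bernstein component of $C_c^\infty(G/H)$ is a finitely generated
representation. Up to equivalence, only finitely many pairs of a block and such a
representation occur. There is no assumption on $p$.
\end{abstract}

\section{Introduction}

In this paper, we prove that the branching problem for a pair of reductive
$p$-adic groups is controlled by finitely many finitely generated
representations, even if the multiplicities are infinite. From this we derive a
uniform bound for the lengths of all multiplicity spaces and of their higher
analogues.

For real groups, such a bound is a theorem of M.~Kitagawa
\cite[Theorem 1.4]{Ki}. Let $V$ and $V'$ be irreducible Harish-Chandra modules of
a reductive group and of a reductive subgroup $G'$. He shows that the length of
the $\mathcal U(\lie g)^{G'}$-module $H_j(\lie g',K';V\otimes V')$ is bounded
independently of $V$, $V'$ and $j$. Thus multiplicities are always uniformly
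finite when they are measured by the commuting algebra. His proof rests on
holonomic $\mathcal D$-modules and the Beilinson--Bernstein correspondence.
Neither tool is available for smooth representations of $p$-adic groups.

The $p$-adic finiteness theorems known to us concern spherical subgroups or
special representations. Finiteness of multiplicities is proved by P.~Delorme
\cite{De} for symmetric spaces and by Y.~Sakellaridis and A.~Venkatesh \cite{SV}
for wavefront spherical varieties of split groups. For spherical spaces, finite
multiplicities imply finite generation of the Bernstein components of
$C_c^\infty(G/H)$ \cite{AAG} and finiteness of homological multiplicities
\cite{AS}. Euler--Poincar\'e characteristics are studied in \cite{Pr} for
classical branching laws and in \cite{APS} for theta lifts. We treat all
reductive subgroups and all irreducible representations.

Let us state the results. Let $G$ be the group of points of a connected reductive
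group over a finite extension $F$ of $\mathbb Q_p$, and $H$ that of a reductive
subgroup. We write $\cZ(G,H)$ for the algebra of distributions $z$ on $G$ which
are invariant under conjugation by $H$ and satisfy
$z*C_c^\infty(G)\subset C_c^\infty(G)$. It acts on every smooth representation of
$G$ by $H$-endomorphisms, and it replaces $\mathcal U(\lie g)^{G'}$. For $H=G$ it
is the Bernstein center.

\begin{theorem}[Theorem \ref{thm:length}]\label{thm:A}
Suppose that $H$ is connected as an algebraic group. There is a constant $C$ such
that
\[
 \Len_{\cZ(G,H)}\bigl(H_j(H,\pi\otimes\pi')\bigr)\le C
\]
for all irreducible smooth representations $\pi$ of $G$ and $\pi'$ of $H$, and
all $j$.
\end{theorem}

In particular, the Euler--Poincar\'e characteristic of $(\pi,\pi')$ is defined
for every such pair, in the Grothendieck group of $\cZ(G,H)$-modules of finite
length.

Theorem \ref{thm:A} follows from two theorems on $\cS(X)=C_c^\infty(X)$ for
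$X=G/H$. For a representation $V$, let $\Add(V)$ be the class of direct summands
of direct sums of copies of $V$, and $V_\fs$ the component of $V$ in a Bernstein
block $\fs$.

\begin{theorem}[Theorem \ref{thm:type}]\label{thm:B}
For each block $\fs$, there is a finitely generated direct summand $N$ of
$\cS(X)_\fs$ such that $\Add(\cS(X)_\fs)=\Add(N)$.
\end{theorem}

Being a direct sum of finitely generated representations is a much weaker
property. For example, the coinvariants of the $\ZZ$-module
$\bigoplus_k\CC[z^{\pm1}]/(z-1)^k$ have infinite length over its endomorphism
algebra.

\begin{theorem}[Theorem \ref{thm:patterns}]\label{thm:C}
There is a finite set $\lie S$ of blocks of $G$ such that every block $\fs$ is
equivalent to some $\fs'\in\lie S$ by an equivalence which carries
$\Add(\cS(X)_\fs)$ onto $\Add(\cS(X)_{\fs'})$.
\end{theorem}

Such an equivalence preserves the non-vanishing of $\Ext^j_G(\cS(X),\pi)$. Hence
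the distinction problem for any reductive subgroup is reduced to representations
of bounded depth. We do not compute $C$ or $\lie S$, and the proofs use that $F$
has characteristic zero.

The method is semiclassical. We cut $\cS(X)$ into finitely generated summands
attached to invariant open and closed subsets of $T^*X$. Let $m\in T^*X$ have a
closed orbit. If the moment of $m$ is nilpotent, then a neighborhood of $m$ is
equivariantly symplectomorphic to a neighborhood of the shorter covector
$\varpi^2m$. Over a $p$-adic field, such a map can be quantized without error
terms. So the summands of high frequency repeat those of lower frequency, which
gives Theorem \ref{thm:B}. If the moment has a semisimple part $s$, the same is
true after a translation functor moving $s$ to $\varpi^2s$. This gives Theorem
\ref{thm:C}.

Several ingredients have well-known ancestors. Lowering the level when the
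leading term is nilpotent, and descending to a centralizer when it is not, go
back to R.~Howe and A.~Moy \cite{HM}. When $p$ does not divide the order of the
Weyl group, J.~Adler, J.~Fintzen, M.~Mishra and K.~Ohara \cite{AFMO} prove that
every block is equivalent to a depth-zero block of a twisted Levi subgroup; see
also \cite{DF}. Reductions to depth zero are known for the distinction of tame
supercuspidal representations by symmetric subgroups \cite{HaMu} and for
Gelfand--Graev representations \cite{GG}. Theorem \ref{thm:C} reaches only
bounded depth, but holds for all $p$ and all reductive $H$. Proposition
\ref{prop:reconstruct} is a variant of the equivalences between representations
and coefficient systems due to H.~Wang, J.-F.~Dat and T.~Lanard (see \cite{La}),
which build on \cite{SS,MS}. The microlocal point of view on branching laws is
that of \cite{NV}. Subsection \ref{ss:preq} adapts B.~Kostant's prequantization
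and symplectic spinors \cite{Ko}. Lemma \ref{lem:slice} is proved by the Moser
argument behind the symplectic slice theorem \cite{GS,Lo}.

Section 2 collects facts on buildings, slices and Heisenberg groups. In Section
3, we describe representations of growing depth as sheaves on $\lie g^*$. The
summands of $\cS(X)$ are constructed in Section 4, and the translation functor in
Section 5. The three theorems are proved in Section 6.

\subsection*{Notation and convention}

Let $\lie o$, $\varpi$ and $\val$ be the ring of integers, a uniformizer and the
normalized valuation of $F$. Fix a character $\psi$ of $F$ with conductor
$\lie o$. Algebraic groups over $F$ are written in boldface, with $G=\alg G(F)$
and Lie algebra $\lie g$. The group $\alg G$ is connected; other reductive groups
may be disconnected. Adjoint and coadjoint actions are written by juxtaposition.
The Jordan decomposition in $\lie g^*$ is defined by an invariant form. For a
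lattice $\Lambda$, put $\Lambda^\perp=\{\xi:\xi(\Lambda)\subset\lie o\}$.

Manifolds are $F$-analytic, $\cS(M)=C_c^\infty(M)$, and \emph{clopen} means open
and closed. Representations of $G$ are smooth and complex. Modules over algebras
with local units are non-degenerate. The letter $n$ denotes a large integer,
often suppressed from the notation, and we put
\[
 \ep=\varpi^n,\qquad \hbar=\ep^2,\qquad t=\varpi^2 .
\]

\section{Preliminary}

\subsection{Building and depth}

Let $\cB$ be the extended building of $G$, on which $G$ acts properly and
cocompactly. Put $\Lambda_x=\lie g_{x,0+}$ for $x\in\cB$. For (i) and (ii) below,
see \cite{MP,KP} and \cite[1.2]{BKV}; for (iii), see \cite{Be74,Be84,SS}.

\begin{fact}\label{fact:building}
\begin{enumerate}[(i)]
\item We have $g\Lambda_x=\Lambda_{gx}$, and $\Lambda_x$ is constant on facets.
For each apartment, there are a basis $(Z_i)$ of $\lie g$ and affine functions
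$\alpha_i$ such that $\Lambda_x=\{\sum c_iZ_i:\val(c_i)+\alpha_i(x)>0\}$ on the
apartment.
\item For large $n$, the set $K_x=\exp(\hbar\Lambda_x)$ is the Moy--Prasad group
$G_{x,2n+}$. The category $\Rep_n$ of representations with $V=\sum_xV^{K_x}$,
that is, of depth at most $2n$, is a product of finitely many Bernstein blocks.
Every block lies in $\Rep_n$ for large $n$.
\item A finitely generated representation has a finite resolution by finitely
generated projective ones. For a compact open subgroup $K$, the dimension of
$\pi^K$ is bounded on irreducible representations $\pi$.
\end{enumerate}
\end{fact}

By (i), $\Lambda_x\subset\Lambda_{x'}$ for $x'$ near $x$, and
\begin{equation}\label{eq:convex}
 \Lambda_z=(\Lambda_z\cap\Lambda_x)+(\Lambda_z\cap\Lambda_y)\qquad(z\in[x,y]).
\end{equation}
The invariant open set $D_0=\bigcup_x\Lambda_x^\perp\subset\lie g^*$ is also
closed. Indeed, if $\xi_j\to\xi$, then $|\xi(Z_i)|\le|\xi_j(Z_i)|$ for all $i$
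and large $j$. So the union over one apartment is closed, and the translates of
this apartment by a compact group cover $\cB$.

\subsection{Invariant neighborhood}

For a representation $E$ of a reductive group $\alg R$ over $F$, choose
homogeneous generators $q_i$ of positive degree of the invariant polynomials. We
set
\[
 E^{(0)}=\{e:|q_i(e)|\le1\text{ for all }i\},\qquad E^{(k)}=\varpi^kE^{(0)} .
\]
These sets are invariant and clopen. We call a rational point \emph{polystable}
if its algebraic orbit is Zariski closed. The next fact contains Luna's slice
theorem \cite{Lu} on rational points; see \cite[Section 2.3]{AG}.

\begin{fact}\label{fact:luna}
Let a reductive group $\alg L$ act on a smooth affine variety $\alg M$.
\begin{enumerate}[(i)]
\item The closure of each $L$-orbit in $\alg M(F)$ contains a polystable point.
\item Let $m$ be polystable. Its stabilizer $\alg R$ is reductive. Let $E$ be an
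$\alg R$-stable complement of $\lie lm$ in $T_m\alg M$. For large $k$, there is
an equivariant analytic open embedding $L\times^RE^{(k)}\to\alg M(F)$ with closed
image, which sends $[1,0]$ to $m$ and is tangent to the inclusion of $E$. For a
linear action, one can take $[l,e]\mapsto l(m+e)$.
\end{enumerate}
\end{fact}

The image in (ii) is closed because Luna's map is the base change of an \'etale
map of quotients, and the latter is a homeomorphism between small compact open
sets of rational points.

\begin{definition}
Let $G$ act on a manifold $O$. A \emph{generating pair} consists of a compact
open set $\Omega$ with $G\Omega=O$ and a compact set $\Sigma\subset G$ with the
following property. If $m$ and $gm$ lie in $\Omega$, then
$g=\sigma_r\cdots\sigma_1$ with $\sigma_i\in\Sigma$ and
$\sigma_i\cdots\sigma_1m\in\Omega$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:generating}
The $R$-space $E^{(0)}$ has a generating pair $(\Lambda\cap E^{(0)},\Sigma)$ with
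$\Lambda$ a lattice. In particular, the images in Fact \ref{fact:luna} (ii) form
a basis of invariant neighborhoods of $m$.
\end{lemma}

\begin{proof}
Fix a norm on $E$ with values in $|F|$. Suppose that no lattice meets all orbits
in $E^{(0)}$. Then there are $e_j\in E^{(0)}$, each of minimal norm in its orbit,
with $\|e_j\|\to\infty$. Rescale them to norm one and take a limit point $e$.
All $q_i$ vanish at $e$, so $\|re\|<1$ for some $r\in R$ by Fact
\ref{fact:luna} (i). This contradicts the minimality. Hence $E^{(0)}=R\Omega_1$
with $\Omega_1$ compact open.

Take a Cartan decomposition $R=\Sigma_0A\Sigma_0$, where $\Sigma_0$ is compact
and $A$ is the lattice of values at $\varpi$ of the cocharacters of a maximal
split torus. Let $e,re\in\Omega_1$ and $r=\sigma a\sigma'$. Join $1$ to $a$ in
$A$ by bounded steps, staying at a bounded distance from the segment. The
valuations of the weight coordinates of $a'\sigma'e$ are affine in $a'$ and are
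bounded below at both ends. So all intermediate vectors lie in a fixed lattice
$\Lambda\supset\Omega_1$. Finally, $\Lambda\cap E^{(0)}$ is covered by finitely
many translates of $\Omega_1$, which accounts for one more step at each end.
\end{proof}

\subsection{Twisted convolution}

Let $(\mathbb E,\omega)$ be a symplectic vector bundle of rank $2d$ on a manifold
$M$. We write $\cW(\mathbb E)$ for the algebra $\cS(\mathbb E)$, in which $a$
stands for $\int a(m,v)\tau_v\,dv$ with the self-dual measure on each fiber, and
\begin{equation}\label{eq:heis}
 \tau_v\tau_w=\psi(-\tfrac12\omega(v,w))\,\tau_{v+w}.
\end{equation}
It has local units. The algebra $\cS(M)$ and the elements $\tau_v$ for sections
$v$ act on its modules. For a Lagrangian subbundle $\cV$ and a module $\cE$, let
$\cE_\cV$ be the coinvariants under $\tau_v$ for the sections $v$ of $\cV$. Then
$\cE_\cV=\cW(\mathbb E)_\cV\otimes_{\cW(\mathbb E)}\cE$. In a local symplectic
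frame adapted to $\cV$, the Stone--von Neumann theorem gives
$\cE\simeq\cS(F^d)\otimes\cE_\cV$.

\begin{lemma}\label{lem:polarization}
Let $\mathbb E$ be an $L$-equivariant symplectic bundle on $L\times^RE^{(k)}$,
and $\cV,\cV'$ invariant Lagrangian subbundles. Suppose that their fibers at
$m=[1,0]$ are isomorphic $R$-modules. Then, after increasing $k$, the right
modules $\cW(\mathbb E)_\cV$ and $\cW(\mathbb E)_{\cV'}$ are $L$-equivariantly
isomorphic.
\end{lemma}

\begin{proof}
Apply the Stone--von Neumann theorem in frames adapted to $\cV$ and to $\cV'$.
We see that the local homomorphisms between the two modules form a locally
constant sheaf of rank one, on which $L$ acts smoothly. Its stalk at $m$ is
spanned by the usual intertwining integral between Schr\"odinger models. This
integral depends only on Haar measures on $\cV_m/I$ and $\cV'_m/I$, where
$I=\cV_m\cap\cV'_m$. These two $R$-modules are dual to each other and have the
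same determinant, which therefore has absolute value one. So $R$ acts trivially
on the stalk.

Choose a non-vanishing section near $m$. Let $(\Omega,\Sigma)$ be a generating
pair for $E^{(0)}$. The section agrees with all its $\Sigma$-translates near $m$,
hence on $\varpi^k\Omega$ for large $k$. Since $(\varpi^k\Omega,\Sigma)$ is a
generating pair for $E^{(k)}$, the restriction to $\varpi^k\Omega$ extends to an
invariant non-vanishing section on $L\times^RE^{(k)}$.
\end{proof}

\section{Asymptotic module}

In this section, we set up a language for identities which hold exactly for large
$n$. We then show that it loses no information on representations in $\Rep_n$.

\subsection{Germ and asymptotic space}

A \emph{germ} is a sequence $(E_n)$ of complex vector spaces defined for large
$n$. A morphism of germs is a sequence of linear maps, two sequences being
identified if they agree for large $n$. Germs of representations are defined in
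the same way. If a property holds for large $n$ along every sequence of objects,
then for large $n$ it holds for all objects, since otherwise we could choose a
sequence of counterexamples. We call this the \emph{diagonal argument}.

An \emph{asymptotic space} is an ind-object of the category of germs, that is, a
filtered system of germs, called its \emph{pieces}. A morphism is given piece by
piece. An identity of morphisms holds on each piece for large $n$, with a
threshold depending on the piece. Asymptotic spaces form an abelian category with
an exact tensor product. An ordinary algebra, such as $\cS(M)$ or
$\cW(\mathbb E)$, is regarded as the system of its finite-dimensional subspaces.
The word \emph{fixed} will mean independent of $n$ when applied to a set.

Let $\cA_G$ be the asymptotic convolution algebra whose pieces consist of the
measures on $G$ supported in a fixed compact set and bi-invariant under
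$\exp(\hbar\Lambda)$ for a fixed lattice $\Lambda\subset\lie g$. In the
coordinate $Z\mapsto\exp(\hbar Z)$, the group law tends to addition uniformly on
compact sets. Hence the Fourier transform gives a homomorphism
$\cS(\lie g^*)\to\cA_G$. Write $e_\Omega$ for the image of the characteristic
function of a compact open set $\Omega$. We normalize signs so that
$e_{\xi+\Lambda^\perp}$ is the idempotent of the character
$\exp(\hbar Z)\mapsto\psi(-\xi(Z))$ of $\exp(\hbar\Lambda)$. The $e_\Omega$ are
local units, and $ge_\Omega g^{-1}=e_{g\Omega}$.

An \emph{asymptotic $G$-module} is an $\cA_G$-module $\cE$ in asymptotic spaces.
Equivalently, $G$ acts on $\cE$, uniformly on compact subsets of $G$, and each
piece is pointwise invariant under some $\exp(\hbar\Lambda)$. We say that $\cE$
is \emph{small} if every $e_\Omega\cE$ is a germ. For an invariant clopen set
$D\subset\lie g^*$, we say that $\cE$ \emph{lives on $D$} if $e_\Omega\cE=0$
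whenever $\Omega\cap D=\emptyset$. Every module is canonically the direct sum of
a part living on $D$ and a part living on its complement.

A germ $V=(V_n)$ of representations gives a small module $V^\flat$ with pieces
$V_n^{\exp(\hbar\Lambda)}$. We write $e_x=e_{\Lambda_x^\perp}$; it is the
idempotent of $K_x$.

\begin{lemma}\label{lem:support}
Let $V_n\in\Rep_n$ and $k\ge0$. Then $V^\flat$ lives on $t^kD_0$ if and only if
$V_n\in\Rep_{n-k}$ for large $n$.
\end{lemma}

\begin{proof}
If $\xi+\Lambda^\perp$ does not meet $t^kD_0$, then the corresponding character
is non-trivial on $\exp\hbar(\Lambda\cap t^{-k}\Lambda_x)$ for every $x$. So
$e_{\xi+\Lambda^\perp}$ kills $\Rep_{n-k}$. Conversely, the compact set
$\Lambda_x^\perp\cap t^kD_0$ is covered by finitely many $t^k\Lambda_y^\perp$,
and there are finitely many $\Lambda_x$ modulo $G$.
\end{proof}

\subsection{Reconstruction of representations}

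\begin{proposition}\label{prop:reconstruct}
The functor $V\mapsto V^\flat$ is an equivalence from the category of germs with
$V_n\in\Rep_n$ to the category of small modules living on $D_0$.
\end{proposition}

\begin{proof}
Let $\cE$ be small and live on $D_0$. Take a compact set $\Delta\subset\cB$
containing a translate of every ball of radius $10$. Put
$\Omega=\bigcup_{x\in\Delta}\Lambda_x^\perp$. For large $n$, the finitely many
$e_x$ with $x\in\Delta$ are commuting idempotents of $(e_\Omega\cE)_n$ satisfying
the Boolean relations of the sets $\Lambda_x^\perp$. Let $V_x$ be their images.
The elements $g$ with $g\Delta\cap\Delta\ne\emptyset$ form a compact set. So for
large $n$ they give maps $V_x\to V_{gx}$ ($x,gx\in\Delta$) compatible with
products and with the idempotents. Fix such an $n$, so large that each $K_x$
fixes the ball of radius $10$ around $x$ pointwise.

By transport of structure, we obtain a $G$-equivariant family $(V_x)_{x\in\cB}$
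and maps $p_{xy}\colon V_y\to V_x$, induced by $e_x$, for $d(x,y)\le5$. They obey
the following rule.
\begin{itemize}
\item[$(*)$] In a composition of these maps through points at mutual distance at
most $5$, an intermediate point $z$ may be omitted if $\Lambda_z$ lies in the sum
of the lattices of the other points.
\end{itemize}
For arbitrary $x$ and $y$, define $p_{xy}$ by composing along a subdivision of
$[x,y]$. By $(*)$ and \eqref{eq:convex}, it does not depend on the subdivision.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:transport}
 p_{xy'}=p_{xy}p_{yy'}\qquad\text{if }\Lambda_y\subset\Lambda_{y'}
 \text{ and }d(y,y')\le1 .
\end{equation}
First suppose that $y'$ is sufficiently near $y$, depending on $x$ and $y$. Then
the three points lie in one of finitely many apartments. Divide $[x,y]$ and
$[x,y']$ into the same number of equal steps of length less than one, with
vertices $x_i$ and $x_i'$ and $x_0=x_0'=x$. We have
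$\Lambda_{x_i}\subset\Lambda_{x_i'}$. Moreover,
\[
 \Lambda_{x_i'}\subset\Lambda_{x_{i-1}}+\Lambda_{x_{i+1}'}\qquad(i\ge1).
\]
To see this, let $\alpha\in\alpha_j+\ZZ$ satisfy
$\alpha(x_i')>0\ge\alpha(x_{i+1}')$. Then $\alpha(x)>0$, and $\alpha(x_i)\ge0$ by
nearness, so $\alpha(x_{i-1})>0$. We now show
$p_{xx_i'}=p_{xx_i}p_{x_ix_i'}$ by induction. The case $i=1$ is $(*)$. Omitting
$x_i'$ and inserting $x_{i+1}$, we get
\[
 p_{xx_{i+1}'}=p_{xx_{i-1}}p_{x_{i-1}x_i}p_{x_ix_i'}p_{x_i'x_{i+1}'}
 =p_{xx_{i+1}}p_{x_{i+1}x_{i+1}'} .
\]
In the general case, $\Lambda_z\subset\Lambda_{y'}$ for $z\in[y,y']$. By the
first case and $(*)$, the map $p_{xz}p_{zy'}$ is locally constant in
$z\in[y,y']$. This proves \eqref{eq:transport}.

\emph{Step 2.} Let $V$ be the quotient of $\bigoplus_xV_x$ identifying
$v\in V_{y'}$ with $p_{yy'}v$ for $y,y'$ as in \eqref{eq:transport}. It is an
object of $\Rep_n$. By Step 1, the maps $p_{xy}$ define a retraction $V\to V_x$.
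Thus $V_x\subset V^{K_x}$. We show that equality holds.

Let $\bar e_x$ be the averaging over $K_x$ on $V$. If $d(x,y)\le1$ and
$v\in V_y$, then $e_xv$ belongs to $V_z$ for all $z\in[x,y]$ by
\eqref{eq:convex}. Its class in $V$ is locally constant in $z$, hence constant.
So $\bar e_xv=p_{xy}v\in V_x$. If $d(x,y)>1$, take $z\in[x,y]$ with $d(z,y)=1$.
The exponential map identifies $\Lambda_z/(\Lambda_z\cap\Lambda_y)$ with
$K_z/(K_z\cap K_y)$ as a group. This holds for large $n$ uniformly, as there are
finitely many such pairs of lattices modulo $G$. By \eqref{eq:convex},
$K_z=(K_z\cap K_x)(K_z\cap K_y)$. Hence
$\bar e_xV_y=\bar e_x\bar e_zV_y\subset\bar e_xV_z$. Induction on the distance
gives $V^{K_x}=V_x$.

\emph{Step 3.} Letting $n$ vary, we have equivariant isomorphisms
$e_x\cE\simeq e_xV^\flat$. They agree over $\Lambda_x^\perp\cap\Lambda_y^\perp$
when $d(x,y)\le1$, and then for all $x,y$ by \eqref{eq:convex}. By Lemma
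\ref{lem:support}, they glue to a natural isomorphism $\cE\simeq V^\flat$.

If $\cE=W^\flat$ with $W_n\in\Rep_n$, the natural map $V\to W$ is bijective on
$K_x$-invariants for all $x$. Its kernel and cokernel lie in $\Rep_n$ by Fact
\ref{fact:building} (ii), so they vanish.
\end{proof}

For an invariant clopen set $D\subset D_0$, let $\Rep_n(D)$ consist of the
objects of $\Rep_n$ killed by $e_{\Lambda_x^\perp\setminus D}$ for all
$x\in\Delta$. The proposition and the diagonal argument show that
\begin{equation}\label{eq:split}
 \Rep_n=\Rep_n(D)\times\Rep_n(D_0\setminus D)
\end{equation}
for large $n$. In particular, $\Rep_n(D)$ is a product of blocks. Lemma
\ref{lem:support} gives $\Rep_n(t^kD_0)=\Rep_{n-k}$ for large $n$.

\section{Quantization of the cotangent bundle}

\subsection{Prequantum module}\label{ss:preq}

Let $M$ be a manifold with a $1$-form $\theta$ such that $\omega=d\theta$ is
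symplectic. In a chart, put $I(m,m')=\theta_{(m+m')/2}(m'-m)$. Consider points of
a compact set at mutual distance $O(\ep)$. Taylor's formula gives the following
statements modulo $O(\ep^3)$. The quantity $I$ does not depend on the chart.
Adding $d\varphi$ to $\theta$ adds $\varphi(m')-\varphi(m)$ to $I(m,m')$.
Finally,
\begin{equation}\label{eq:triangle}
 I(m,m')+I(m',m'')-I(m,m'')\equiv\tfrac12\omega_m(m'-m,m''-m').
\end{equation}
Errors $O(\ep^3)$ are invisible to $\psi(\cdot/\hbar)$ for large $n$. For a
function $f$ on $M$, put
\[
 \tau_vf(m)=\psi\bigl(-I(m,m+\ep v)/\hbar\bigr)\,f(m+\ep v).
\]

\begin{definition}
The asymptotic space $\cP(M)$ has as pieces the spaces of functions $f$ supported
in a fixed compact set and satisfying $\tau_vf(m)=f(m)$ for $(m,v)$ in a fixed
neighborhood of the zero section of $TM$.
\end{definition}

For $f$ in a piece and bounded $v$, the formula \eqref{eq:triangle} shows that
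$\tau_vf(m)$ is unchanged if the point $m+\ep v$ is moved by $O(\ep^2)$. So the
definitions do not depend on charts. It also shows that \eqref{eq:heis} holds.
Hence $\cP(M)$ is a $\cW(TM)$-module. If $\kappa\colon M\to M'$ is an isomorphism
with $\kappa^*\theta'=\theta+d\varphi$, then
\begin{equation}\label{eq:functorial}
 f'(\kappa m)=\psi(\varphi(m)/\hbar)f(m)
\end{equation}
defines an isomorphism $\cP(M)\simeq\cP(M')$, compatible with the isomorphism
$\cW(TM)\simeq\cW(TM')$ given by $d\kappa$.

Suppose that $G$ acts on $M$ preserving $\theta$. The moment map
$\mu\colon M\to\lie g^*$ is given by $\mu_Z(m)=\theta(Zm)$. Let
$gf(m)=f(g^{-1}m)$. Since $\mu_Z$ is constant along the flow of $Z$, for bounded
$Z$ we have
\begin{equation}\label{eq:infinitesimal}
 \exp(\ep Z)f(m)=\psi(-\mu_Z(m)/\ep)\,\tau_{-Zm}f(m),\qquad
 \exp(\hbar Z)f=\psi(-\mu_Z)f .
\end{equation}
So $\cP(M)$ is an asymptotic $G$-module on which $\cS(\lie g^*)$ acts through
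$\mu$. The action of $\cW(TM)$ is $G$-equivariant.

\subsection{Schwartz space}

From now on, $X=G/H$ with base point $x_0$, and
$M=T^*X=G\times^H\lie h^\perp$ with the canonical $1$-form. It is a clopen subset
of the rational points of the smooth affine variety $\alg M=T^*(\alg G/\alg H)$.
Scalars act on $M$ along the fibers. Let $\cV\subset TM$ be the vertical
subbundle.

Let $\cQ$ be the asymptotic $G$-module whose pieces consist of the functions on
$X$ supported in a fixed compact set and invariant under $\exp(\hbar\Lambda)$
for a fixed $\Lambda$. In charts, the last condition amounts to invariance under
translations by $\hbar$ times a fixed lattice. The invariant measure on $X$
determines Haar measures on the fibers of $M$.

\begin{lemma}\label{lem:Q}
Integration along the fibers induces an isomorphism $\cP(M)_\cV\simeq\cQ$ of
asymptotic $G$-modules. Hence $\cS(M)$ acts on $\cQ$. In a chart $B\subset F^d$,
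the characteristic function of $B\times(\xi+\Lambda^\perp)$ projects onto the
functions on $B$ with $f(x+\hbar a)=\psi(\xi a)f(x)$ for $a\in\Lambda$.
\end{lemma}

\begin{proof}
The map is equivariant, so we may work on a small ball $B$, where
$\theta=\xi\,dx$. Consider the invertible transform
\[
 \hat f(u,y)=\int f(y+\ep u,\xi)\,\psi(-\xi u/\ep)\,d\xi .
\]
It turns $\tau_{(v,0)}$ into the translation $u\mapsto u+v$, and $\tau_{(0,w)}$
into multiplication by $\psi(wu)$. So invariance of $f$ under a fixed lattice of
$\tau$'s means that $\hat f(\cdot,y)$ lies in a fixed finite-dimensional subspace
of $\cS(F^d)$. Multiplication by $\psi(\xi a)$ becomes the translation
$(u,y)\mapsto(u-\ep a,y+\hbar a)$, and on such functions the shift in $u$ has no
effect. So a bound on $\xi$ in the support of $f$ corresponds to invariance in
$y$ under $\hbar$ times a lattice. Therefore
$\cP(T^*B)\simeq\cS(F^d)\otimes\cQ|_B$. The coinvariants under the
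$\tau_{(0,w)}$ are given by evaluation at $u=0$, which is the fiber integral.
\end{proof}

For an open set $O\subset M$, put $\cQ(O)=\cS(O)\cQ$. If $\Omega$ is compact
open, then $\cQ(\Omega)$ is a germ of finite-dimensional subspaces of $\cS(X)$.
By the lemma,
\begin{equation}\label{eq:shift}
 \cQ(\Omega)_{n-1}=\cQ(t\Omega)_n\qquad\text{for large }n.
\end{equation}

\subsection{Finitely generated summand}

Put $O_0=G\times^H(\lie h^\perp)^{(0)}$. We call $O\subset M$ \emph{bounded} if
it is $G$-invariant, clopen, and contained in $t^{-k}O_0$ for some $k$.

\begin{proposition}\label{prop:N}
For each bounded $O$, there is a germ $N(O)$ of finitely generated
representations such that
\[
 \Hom(N(O),V)=\Hom_{\cA_G}(\cQ(O),V^\flat)
\]
naturally in germs $V$ of representations. The following hold for large $n$.
\begin{enumerate}[(i)]
\item $N(O\sqcup O')_n\simeq N(O)_n\oplus N(O')_n$ and $N(tO)_n\simeq N(O)_{n-1}$.
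\item If $D\subset D_0$ is invariant and clopen, then $N(O\cap\mu^{-1}D)_n$ is
the component of $N(O)_n$ in $\Rep_n(D)$.
\item Put $N_n=N(O_0)_n$. There are split injections $N_{n-1}\to N_n$ with direct
limit $\cS(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(\Omega_H,\Sigma_H)$ be the generating pair of Lemma \ref{lem:generating}
for $(\lie h^\perp)^{(0)}$, and $K\subset G$ a compact open subgroup. Then
$(K\Omega_H,K\cup\Sigma_H)$ is a generating pair for $O_0$. By scaling and
intersecting, we get a generating pair $(\Omega,\Sigma)$ for $O$ with
$K\subset\Sigma$ and $K\Omega=\Omega$. Define $N(O)_n$ as the quotient of
$\CC[G]\otimes\cQ(\Omega)_n$ by the $G$-submodule generated by
\begin{equation}\label{eq:relation}
 g\otimes f-1\otimes gf\qquad\bigl(f\in\cQ(\Omega\cap g^{-1}\Omega)_n\bigr)
\end{equation}
for $g\in\Sigma$. It is smooth and finitely generated.

Let $g\in G$ be arbitrary. Each point of $\Omega\cap g^{-1}\Omega$ has a compact
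open neighborhood on which one factorization of $g$ is valid. After a finite
partition, we see that \eqref{eq:relation} vanishes in $N(O)_n$ for large $n$.
This is uniform for $g$ in a compact set, since such a set meets finitely many
cosets $gK$. Consequently, a morphism $u\colon\cQ(\Omega)\to V$ respecting the
defining relations extends uniquely to $\cQ(O)\to V^\flat$, by $gug^{-1}$ on
$\cQ(g\Omega)$. This is the universal property.

It implies (i), in view of \eqref{eq:shift}. The representation
$N(O\cap\mu^{-1}D)_n$ is generated by the image of a module living on $D$, so it
lies in $\Rep_n$. There are no non-zero morphisms between modules living on
disjoint sets. With (i) and \eqref{eq:split}, this gives (ii).

For (iii), take $\Omega=K\Omega_H$ and $B=Kx_0$. The finitely many sets
$\Omega\cap g^{-1}\Omega$ ($g\in\Sigma$) are stable under $t$, and each is a
neighborhood of the zero section in $T^*(B\cap g^{-1}B)$. By \eqref{eq:shift}
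and Lemma \ref{lem:Q}, the spaces $\cQ(\Omega\cap g^{-1}\Omega)_n$ increase for
large $n$, with union $\cS(B\cap g^{-1}B)$. The resulting map $N_{n-1}\to N_n$ is
$N(tO_0)_n\to N(O_0)_n$. It splits because $tO_0$ is clopen in $O_0$. The direct
limit is $\CC[G]\otimes\cS(B)$ modulo the relations \eqref{eq:relation} with
$f\in\cS(B\cap g^{-1}B)$. Since $(B,\Sigma)$ is a generating pair for $X$, the
argument above, without the parameter $n$, identifies this quotient with
$\cS(X)$.
\end{proof}

\section{Translation functor}

Fix a semisimple $s\in D_0$, and let $\alg L$ be its stabilizer. Write
$\lie g=\lie l\oplus\lie m$ with $\lie m$ stable under $\alg L$, so that
$\lie l^*\subset\lie g^*$. For $\eta\in\lie l^*$, put
$\omega_\eta(Y,Y')=\eta([Y,Y'])$ on $\lie m$. We set
\[
 \nu=(t-1)s,\quad U=s+(\lie l^*)^{(k)},\quad U'=U+\nu,\quad D=GU,\quad D'=GU' .
\]
For large $k$, Fact \ref{fact:luna} and Lemma \ref{lem:generating} show that
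$D\simeq G\times^LU$ and $D'\simeq G\times^LU'$ are clopen, $D\subset D_0$ and
$D'\subset tD_0$. Also $\omega_\eta$ is non-degenerate for $\eta\in U\cup U'$.
\emph{Shrinking $U$} means increasing $k$.

\subsection{Descent to the centralizer}

Let $\cW_U$ be the algebra $\cW(U\times\lie m)$ of the symplectic bundle with
forms $\omega_\eta$. In the coordinates $(Y,Z)\mapsto\exp(\ep Y+\hbar Z)$ with
$Y\in\lie m$ and $Z\in\lie l$, the group law of $G$ tends uniformly on compact
sets to
\[
 (Y,Z)(Y',Z')=(Y+Y',\,Z+Z'+\tfrac12[Y,Y']_{\lie l}),
\]
and the Haar measure is additive Haar measure. Taking the Fourier transform in
$Z$, we get an $L$-equivariant homomorphism $\cW_U\to\cA_G$.

We describe its local units. Let $\xi$ range over a compact subset of $\lie g^*$,
and let $\Gamma\subset\lie g$ be a sufficiently small lattice. Then
$\exp(\ep Z)\mapsto\psi(-\xi(Z)/\ep)$ is a character of $\exp(\ep\Gamma)$
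depending on $\xi$ modulo $\ep\Gamma^\perp$. Let $e_{\xi,\Gamma}$ be its
idempotent. For compact open $\Omega\subset\lie g^*$, the idempotent $e_\Omega$
is the sum of the distinct $e_{\xi,\Gamma}$ with $\xi\in\Omega$. For compact open
$\Theta\subset U$ and $\Gamma=\Gamma_{\lie l}\oplus\Gamma_{\lie m}$, let
$e_{\Theta,\Gamma}$ be the sum of the distinct $e_{\eta,\Gamma}$ with
$\eta\in\Theta$. It is the image of the normalized characteristic function of
$\Theta\times\Gamma_{\lie m}$. As $\Theta$ grows and $\Gamma$ shrinks, these
elements give local units of $\cW_U$.

A \emph{$(\cW_U,L)$-module} is an asymptotic $L$-module with an equivariant
$\cW_U$-module structure such that the two actions of $\cS(\lie l^*)$ coincide.

\begin{proposition}\label{prop:descent}
The functor $\cE\mapsto\cE^U=\cW_U\cE$ is an equivalence from asymptotic
$G$-modules living on $D$ to $(\cW_U,L)$-modules. Moreover, $\cE$ is small if and
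only if every $e_{\Theta,\Gamma}\cE^U$ is a germ.
\end{proposition}

\begin{proof}
Let $\Omega\subset D$ be compact open. Write each $\xi\in\Omega$ as
$g_\xi\eta_\xi$, with $g_\xi$ and $\eta_\xi$ in fixed compact subsets of $G$ and
$U$. We have $g_\xi^{-1}e_{\xi,\Gamma}g_\xi=e_{\eta_\xi,g_\xi^{-1}\Gamma}$. All
these idempotents are dominated by a single local unit $e$ of $\cW_U$. Hence
\[
 e_\Omega=\sum_{\xi\in\Omega/\ep\Gamma^\perp}
 (e_{\xi,\Gamma}\,g_\xi\,e)(e\,g_\xi^{-1}e_{\xi,\Gamma}).
\]
The number of terms grows with $n$, but all factors lie in one piece $A$ of
$\cA_G$. So $e_\Omega\cE$ is a retract of $A\otimes e\cE$. Conversely,
$e_{\Theta,\Gamma}$ is dominated by $e_\Omega$ for any compact open neighborhood
$\Omega\subset D$ of $\Theta$. This proves the assertion on smallness. It also
shows that $\cE^U=0$ implies $\cE=0$.

Put $\cA^U=\cW_U\cA_G\cW_U$. The functor $\cE\mapsto\cE^U$ to $\cA^U$-modules is
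exact, with left adjoint $\cA_G\cW_U\otimes_{\cA^U}(\cdot)$. The unit is an
isomorphism. The kernel and the cokernel of the counit are killed by
$(\cdot)^U$, so they vanish. Thus the functor is an equivalence.

It remains to show that the multiplication
\[
 \cW_U\otimes_{\cS(\lie l^*)}\cA_L=\cS(\lie m)\otimes\cS(U)\cA_L
 \longrightarrow\cA^U
\]
is an isomorphism, because $\cA^U$-modules are then the same as
$(\cW_U,L)$-modules. Up to the normalization of measures, this map is the
push-forward by $(Y,l)\mapsto\exp(\ep Y)l$. The latter is injective on a compact
set for large $n$, so the multiplication is injective.

Let $e=e_{\Theta,\Gamma}$, and suppose that $ege\ne0$ with $g$ in a fixed compact
set. Comparing characters on $\exp\ep(\Gamma\cap g\Gamma)$, we find
$\eta,\eta'\in\Theta$ with $g\eta'=\eta+O(\ep)$. Applying the analytic map
$D\to G/L$, we get $g=\exp(\ep Y)l$ with $(Y,l)$ in a fixed compact set. Then
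$ege=w\cdot l$ with $w=e\exp(\ep Y)(lel^{-1})$, and $w$ ranges over a fixed
finite subset of $\cW_U$. This proves the surjectivity.
\end{proof}

\subsection{Definition of the functor}

Let $\alg L^{\mathrm{ab}}$ be the torus $\alg L/[\alg L,\alg L]$. Define a
homomorphism $\log\colon L^{\mathrm{ab}}\to\lie l^{\mathrm{ab}}$ by
$d\chi(\log x)=\log_p\chi(x)$ for all algebraic characters $\chi$ over
$\overline F$, where $\log_p$ is Iwasawa's logarithm. Since $\nu$ is
$L$-invariant, $\ell=\nu\circ\log$ is an analytic homomorphism $L\to F$ with
differential $\nu$. The map $\log$ sends an algebraic subgroup into its Lie
algebra. Hence, for an algebraic subgroup $\alg R\subset\alg L$,
\begin{equation}\label{eq:log}
 s|_{\lie r}=0\quad\Longrightarrow\quad\ell|_R=0 .
\end{equation}

Define $J_\eta\in\End(\lie m)$ by
$\omega_\eta(Y,Y')=\omega_{\eta+\nu}(J_\eta Y,Y')$. It is self-adjoint for
$\omega_{\eta+\nu}$, and $J_s=t^{-1}$. The binomial series
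$b_\eta=\varpi^{-1}(tJ_\eta)^{1/2}$ converges near $s$. By equivariance, it
converges on $U$ after shrinking. Then $(\eta,Y)\mapsto(\eta+\nu,b_\eta Y)$ is an
$L$-equivariant isomorphism of symplectic bundles, so $\cW_U\simeq\cW_{U'}$.

Use this isomorphism, and multiply the action of $L$ by the character
$\psi(-\ell/\hbar)$. This gives an equivalence from $(\cW_U,L)$-modules to
$(\cW_{U'},L)$-modules. By Proposition \ref{prop:descent}, we obtain an
equivalence $T$ from modules living on $D$ to modules living on $D'$. Both $T$
and its inverse preserve smallness, and $T$ is compatible with shrinking $U$. For
$s=0$, it is the identity.

\begin{proposition}\label{prop:Tn}
For large $n$, there are equivalences $T_n\colon\Rep_n(D)\to\Rep_n(D')$ such that
$(T_nV_n)^\flat\simeq T(V^\flat)$ naturally in germs $V$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:reconstruct}, $T$ gives an equivalence between the two
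categories of germs of representations. By construction, it commutes with
tensoring by any germ $E$ of vector spaces. Choose finitely generated projective
generators $P_n$ of $\Rep_n(D)$, and put $A_n=\End_G(P_n)$ and $P'=TP$. Then
$A_n$ acts on $P'_n$. The germ $\Hom_G(P_n,V_n)$ represents the functor
$E\mapsto\Hom(E\otimes P,V)$. Therefore
\[
 \Hom_G(P_n,V_n)\simeq\Hom_G(P_n',(TV)_n)
\]
as germs of right $A_n$-modules. So the functors $\Hom_G(P_n',\cdot)$ from
$\Rep_n(D')$ to right $A_n$-modules induce an equivalence on germs. By the
diagonal argument, they are equivalences for large $n$. Let $T_n$ be
$\Hom_G(P_n,\cdot)$ followed by the inverse of $\Hom_G(P'_n,\cdot)$.
\end{proof}

\subsection{Symplectic slice}

Let $\alg M_L\subset\alg M$ be the inverse image under $\mu$ of the set of
$\eta\in\lie l^*$ with non-degenerate $\omega_\eta$. This set is transversal to
the coadjoint orbits. So $\alg M_L$ is a smooth affine symplectic subvariety,
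and the orthogonal complement of its tangent space at $y$ is $\lie my$
\cite{GS}. Put $M_U=\mu^{-1}(U)\subset M$. It is open in $\alg M_L(F)$, and
$\mu^{-1}(D)=G\times^LM_U$.

\begin{lemma}\label{lem:slice}
Let $m\in M$ be polystable with stabilizer $\alg R$, and suppose that $\mu(m)$
has semisimple part $s$. Then there is $a\in L$ centralizing $\alg R$ with the
following property. There are $L$-invariant open neighborhoods $O_L\subset M_U$
of $m$ and $O_L'\subset M_{U'}$ of $m'=a(tm)$, an $L$-equivariant analytic
isomorphism $\kappa\colon O_L\to O_L'$ with $\kappa(m)=m'$, and an analytic
function $\varphi$ on $O_L$ such that
\[
 \kappa^*\theta=\theta+d\varphi,\qquad\varphi(ly)=\varphi(y)+\ell(l).
\]
In particular, $\mu\circ\kappa=\mu+\nu$.
\end{lemma}

\begin{proof}
Write $\mu(m)=s+\xi$ with $\xi\in\lie l^*$ nilpotent. The reductive group
$\alg R$ lies in $\alg L$ and fixes $\xi$. Apply the Jacobson--Morozov theorem to
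the centralizer of $\alg R$ in $\alg L$. We get a cocharacter $\lambda$ over $F$
centralizing $\alg R$ with $\lambda(u)\xi=u^{-2}\xi$. It follows that
$\xi|_{\lie r}=0$. Since $\mu(m)|_{\lie r}=0$, we have $\ell|_R=0$ by
\eqref{eq:log}. Put $a=\lambda(\varpi)$ and $\rho(y)=a(ty)$. Then $m'=\rho(m)$
has stabilizer $\alg R$ and moment $ts+\xi=\mu(m)+\nu$.

\emph{Step 1: tangent spaces.} The symplectic form restricts to
$\lie lm=\lie l/\lie r$ as $\pm\xi([\cdot,\cdot])$, and the adjoint action of $a$
multiplies it by $t$. Let $E_0$ be its radical, and $E_1$ a complement stable
under $\alg R$ and $\lambda$. There is an $\alg R$-stable orthogonal
decomposition
\[
 T_mM_U=E_1\perp(E_0\oplus E_0^*)\perp E_2
\]
with $E_0^*$ isotropic. Let $\beta$ act by $a$ on $E_0\oplus E_1$, by $t$ times
the contragredient of $a$ on $E_0^*$, and by $\varpi$ on $E_2$. Both $\beta$ and
$d\rho$ multiply the symplectic form by $t$. So $A=d\rho\circ\beta^{-1}$ is an
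$\alg R$-equivariant symplectic isomorphism $T_mM_U\to T_{m'}M_{U'}$, and
$A(Zm)=Zm'$ for $Z\in\lie l$.

The orbit $\alg Lm$ consists of the points of $\alg Gm$ whose moment has
semisimple part $s$, so it is closed. The same holds for $\alg Lm'$. Apply Fact
\ref{fact:luna} to $\alg M_L$ at $m$ and $m'$, with slices $E$ and $AE$. We get
an equivariant isomorphism $\kappa_0$ from a neighborhood $L\times^RE^{(j)}$ of
$m$ to a neighborhood of $m'$, with differential $A$. The function $\ell$
descends to $L/R$, so we may regard it as a function on this neighborhood. Put
\[
 \theta_0=\theta+d\ell,\qquad\alpha=\kappa_0^*\theta-\theta_0 .
\]
These forms are $L$-invariant. The pull-back of $\alpha$ to the zero section
vanishes because $\mu(m')=\mu(m)+\nu$. The form $d\alpha$ vanishes at each point
of the zero section because $A$ is symplectic.

\emph{Step 2: Moser's argument.} Expand $\alpha=\sum_{i\ge1}\alpha_i$ by weights
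of the Euler field $\mathsf e$ along the fibers. Then $\alpha=d\varphi_0+\gamma$
with
\[
 \varphi_0=\sum i^{-1}\iota_{\mathsf e}\alpha_i,\qquad
 \gamma=\sum i^{-1}\iota_{\mathsf e}d\alpha_i .
\]
The series are invariant and converge near $m$, and $\gamma$ vanishes to second
order at $m$. Put $\theta_u=\theta_0+u\gamma$, and define a vector field $v_u$ by
$\iota_{v_u}d\theta_u=-\gamma$. In coordinates $y$ centered at $m$, it is a
convergent power series in $y$ and $uy$, of order at least two in $y$. Substitute
$y=\delta^2y'$ and $u=\delta^{-1}u'$ with $\delta\in F^\times$ small. Then all
coefficients of the differential equation become $O(\delta)$. So its power series
solution $\Phi_u$ converges near $m$ for $|u|\le|\delta|^{-1}$. By Cartan's
formula, the derivative of $\Phi_u^*\theta_u$ is $d\Phi_u^*(\theta_u(v_u))$.
Integrating the power series from $0$ to $1$, we obtain
\[
 (\kappa_0\Phi_1)^*\theta=\theta_0+d\varphi_1
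\]
near $m$, for an analytic function $\varphi_1$.

\emph{Step 3: extension.} By uniqueness of solutions, the germs of $\Phi_1$ and
$\varphi_1$ at $m$ are equivariant and invariant, respectively, under $\lie l$
and under each element of $R$. Use the coordinates $(Z,e)\mapsto[\exp Z,e]$, with
$Z$ in an $\alg R$-stable complement of $\lie r$. The restrictions of $\Phi_1$
and $\varphi_1$ to $E$ are power series with $R$-equivariant homogeneous terms.
Summed by degree, they converge on an $R$-invariant neighborhood of $0$. Hence
they extend equivariantly to an $L$-invariant neighborhood of $m$. The same
applies to $\Phi_1^{-1}$, and identities valid near $m$ propagate by
equivariance. We put $\kappa=\kappa_0\Phi_1$ and $\varphi=\ell+\varphi_1$.
\end{proof}

\subsection{Translation of the Schwartz space}

\begin{proposition}\label{prop:local}
In Lemma \ref{lem:slice}, after shrinking $O_L$, we have
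\[
 T\cQ(GO_1)\simeq\cQ(G\kappa(O_1))
\]
for every $L$-invariant open set $O_1\subset O_L$.
\end{proposition}

\begin{proof}
We compute $\cP(GO_1)^U$. Fix a piece of $\cP(GO_1)$ and take $\Gamma$ small. By
\eqref{eq:infinitesimal}, $e_{\Theta,\Gamma}$ acts on the piece as multiplication
by the characteristic function of $\mu^{-1}(\Theta+\ep\Gamma^\perp)$. So
$\cP(GO_1)^U$ consists of the functions supported on the points $\exp(\ep Y)y$,
with $(Y,y)$ in a fixed compact subset of $\lie m\times O_1$. The algebra
$\cW(TM)$ acts on it through $\cW(TM|_{O_1})$. This action commutes with
$\cW_U$, since each element of $\cW(TM)$ is invariant under an open subgroup of
$G$. By Lemma \ref{lem:Q},
\begin{equation}\label{eq:thin}
 \cQ(GO_1)^U\simeq\bigl(\cP(GO_1)^U\bigr)_\cV .
\end{equation}

Put $\tilde f(Y,y)=f(\exp(\ep Y)y)$. The pull-back of $\theta$ by
$(Y,y)\mapsto\exp(Y)y$ is
\[
 \theta|_{M_U}+\mu(y)(e^{-Y}de^Y)
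 =\theta|_{M_U}-\tfrac12\omega_{\mu(y)}(Y,dY)+O(Y^2)\,dY .
\]
Identify $TM|_{O_1}$ with $\lie m\oplus TO_1$. This formula, the
Campbell--Hausdorff formula and \eqref{eq:infinitesimal} give
\begin{align*}
 (\tau_{(Y',v)}\tilde f)(Y,y)
 &=\psi(\tfrac12\omega_{\mu(y)}(Y,Y'))\,(\tau_v\tilde f)(Y+Y',y),\\
 (\exp(\ep Y')\tilde f)(Y,y)
 &=\psi(\tfrac12\omega_{\mu(y)}(Y,Y'))\,\tilde f(Y-Y',y),\\
 (l\tilde f)(Y,y)&=\tilde f(l^{-1}Y,l^{-1}y).
\end{align*}
On the right, $\tau_v$ is the operator of $\cP(O_1)$. The first line shows that
$f\mapsto\tilde f$ identifies $\cP(GO_1)^U$ with $\cS(\lie m)\otimes\cP(O_1)$.
There is the same description for $\kappa(O_1)$ and $U'$. Define
\[
 \tilde f'(b_{\mu(y)}Y,\kappa y)=\psi(\varphi(y)/\hbar)\,\tilde f(Y,y).
\]
A change of $y$ by $O(\ep)$ changes $b_{\mu(y)}Y$ by $O(\ep)$, which has no
effect on a given piece. By \eqref{eq:functorial} and the three formulas,
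$f\mapsto f'$ is an isomorphism $\cP(GO_1)^U\simeq\cP(G\kappa(O_1))^{U'}$ with
the following properties. It is compatible with $\cW_U\simeq\cW_{U'}$. It
satisfies $lf'=\psi(-\ell(l)/\hbar)(lf)'$. It is compatible with the isomorphism
$\cW(TM|_{O_1})\simeq\cW(TM|_{\kappa(O_1)})$ given by $b\oplus d\kappa$.

The first two properties describe exactly the twist in the definition of $T$. By
\eqref{eq:thin} and the third property, it remains to compare the coinvariants
for $\cV$ and for $\cV'=(b\oplus d\kappa)^{-1}\cV$. We have
$\cV'_m\simeq\cV_{m'}\simeq\cV_m$ as $R$-modules, the last isomorphism being
given by $y\mapsto a(ty)$. So Lemma \ref{lem:polarization} applies, and it
finishes the proof.
\end{proof}

\begin{theorem}\label{thm:translation}
Let $O\subset M$ be bounded. After shrinking $U$, the following holds for large
$n$. If $\fs$ is a block in $\Rep_n(D)$ and $\fs'=T_n\fs$, then
\[
 T_n\Add\bigl((N(O)_n)_\fs\bigr)=\Add\bigl((N(O)_{n-1})_{\fs'}\bigr).
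\]
\end{theorem}

\begin{proof}
Let $m\in O$ be as in Lemma \ref{lem:slice}, so that $m'\in tO$. The map $\kappa$
extends to a $G$-equivariant homeomorphism $GO_L\to GO_L'$. Choose invariant
clopen subsets $O_a\ni m$ and $O_b\ni m'$ of $M$, contained in $GO_L\cap O$ and
$GO_L'\cap tO$, respectively. Then $O_m=O_a\cap\kappa^{-1}(O_b)$ and
$O_m'=\kappa(O_m)$ are bounded neighborhoods of $m$ and $m'$.

As $U$ shrinks, the clopen sets $O\cap\mu^{-1}D$ decrease. Their intersection is
the set of points of $O$ whose moment has semisimple part in $Gs$. This set is
closed and invariant, so the $O_m$ cover it by Fact \ref{fact:luna} (i).
Similarly, the $O_m'$ cover the intersection of the sets $tO\cap\mu^{-1}D'$. Both
$O$ and $tO$ are compact modulo $G$. So, after shrinking $U$, there are finitely
many points $m_i$ such that
\[
 O\cap\mu^{-1}D=\bigcup_iO_i,\qquad tO\cap\mu^{-1}D'=\bigcup_iO_i',
\]
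where $O_i=O_{m_i}\cap\mu^{-1}D$ and $O_i'=O_{m_i}'\cap\mu^{-1}D'$.

Since $\mu\circ\kappa=\mu+\nu$ on $O_L$, the sets $O_i$ and $O_i'$ correspond
under $\kappa$. Proposition \ref{prop:local} gives $T\cQ(O_i)\simeq\cQ(O_i')$.
By Propositions \ref{prop:N} and \ref{prop:Tn}, we get
$T_nN(O_i)_n\simeq N(O_i')_n$ for large $n$. Refining the cover to a partition,
we see from Proposition \ref{prop:N} (i) that
\[
 \Add\bigl(N(O\cap\mu^{-1}D)_n\bigr)=\Add\Bigl(\bigoplus_iN(O_i)_n\Bigr),
\]
and likewise for the $O_i'$. The theorem now follows from Proposition
\ref{prop:N} (ii) and $N(tO)_n\simeq N(O)_{n-1}$.
\end{proof}

\section{Application to representation theory}

\subsection{Structure of the Schwartz space}

Recall the finitely generated direct summands $N_n$ of $\cS(X)$ from Proposition
\ref{prop:N} (iii).

\begin{theorem}\label{thm:type}
There is $k\ge0$ such that
\[
 \Add(\cS(X)_\fs)=\Add((N_{n+k})_\fs)
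\]
for all large $n$ and all blocks $\fs$ in $\Rep_n$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:translation} to $O=O_0$ and $s=0$. Then $D'=D$, and we may
take $T_n$ to be the identity. Since $D_0$ is compact modulo $G$, there is $k$
with $t^kD_0\subset D$. Let $n$ be large and $\fs$ a block in $\Rep_n$. For every
$j\ge n+k$, the block lies in $\Rep_{j-k}\subset\Rep_j(D)$. Hence
$\Add((N_j)_\fs)=\Add((N_{j-1})_\fs)$. By Proposition \ref{prop:N} (iii),
$\cS(X)$ is the direct sum of $N_{n+k}$ and of direct summands of the $N_j$ with
$j>n+k$. This proves the theorem.
\end{proof}

\begin{theorem}\label{thm:patterns}
There is $n_0$ such that, for every block $\fs$, there are a block $\fs'$ in
$\Rep_{n_0}$ and a $\CC$-linear equivalence $\fs\simeq\fs'$ carrying
$\Add(\cS(X)_\fs)$ onto $\Add(\cS(X)_{\fs'})$.
\end{theorem}

\begin{proof}
Take $k$ as in Theorem \ref{thm:type}, and put $O=t^{-k}O_0$. Then
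$N(O)_n\simeq N_{n+k}$. For each semisimple $s\in D_0$, Theorem
\ref{thm:translation} provides an invariant clopen neighborhood $D$ of $s$. The
set $D_0$ is closed and is compact modulo $G$. By Fact \ref{fact:luna} (i),
finitely many of these neighborhoods cover it.

By \eqref{eq:split}, there is $n_0$ such that, for $n>n_0$, every block $\fs$ in
$\Rep_n$ lies in $\Rep_n(D)$ for one of them. Enlarge $n_0$ so that the
preceding results apply to these finitely many $D$. The block $\fs'=T_n\fs$ lies
in $\Rep_n(tD_0)=\Rep_{n-1}$. Theorems \ref{thm:type} and \ref{thm:translation}
give
\[
 T_n\Add(\cS(X)_\fs)=T_n\Add((N_{n+k})_\fs)
 =\Add((N_{n-1+k})_{\fs'})=\Add(\cS(X)_{\fs'}).
\]
We repeat this until we reach $\Rep_{n_0}$.
\end{proof}

\subsection{Length of multiplicity spaces}

We write $H_j(H,\cdot)$ for the left derived functors of coinvariants on smooth
representations. By Shapiro's lemma, $H_j(H,\pi)\simeq H_j(G,\cS(X)\otimes\pi)$,
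so $\End_G(\cS(X))$ acts on $H_j(H,\pi)$.

\begin{lemma}\label{lem:length}
Let $\Phi$ be a $\CC$-linear functor from representations to vector spaces which
commutes with direct sums. If $V\in\Add(N)$, then
$\Len_{\End_G(V)}\Phi(V)\le\dim\Phi(N)$.
\end{lemma}

\begin{proof}
Write $V=e(N\otimes E)$ for a non-zero vector space $E$ and an idempotent $e$ of
$A=\End_G(N\otimes E)$. The module $\Phi(N)\otimes E$ has length $\dim\Phi(N)$
over the subalgebra $\End_\CC(E)$, so its length over $A$ is at most
$\dim\Phi(N)$. Multiplication by $e$ is exact, and it sends a simple $A$-module
to zero or to a simple module of $eAe=\End_G(V)$.
\end{proof}

\begin{theorem}\label{thm:length}
\begin{enumerate}[(i)]
\item There is a constant $C$ such that
$\Len_{\End_G(\cS(X))}H_j(H,\pi)\le C$ for all irreducible representations $\pi$
of $G$ and all $j$.
\item If $\alg H$ is connected, there is a constant $C$ such that
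$\Len_{\cZ(G,H)}H_j(H,\pi\otimes\pi')\le C$ for all irreducible representations
$\pi$ of $G$ and $\pi'$ of $H$, and all $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Phi=H_j(G,(\cdot)\otimes\pi)$. The dual of $\Phi(V)$ is
$\Ext^j_G(V,\pi^\vee)$. So $\Phi(V)=\Phi(V_\fs)$, where $\fs$ is the block of
$\pi^\vee$. Let $T\colon\fs\to\fs'$ be the equivalence of Theorem
\ref{thm:patterns}, and put $N=T^{-1}((N_{n_0+k})_{\fs'})$. By Theorem
\ref{thm:type}, $\cS(X)_\fs\in\Add(N)$. Lemma \ref{lem:length} bounds the length
in (i) by
\[
 \dim\Ext^j_G(N,\pi^\vee)=\dim\Ext^j_G(N_{n_0+k},T\pi^\vee).
\]
Here $T\pi^\vee$ is irreducible, and $N_{n_0+k}$ is one finitely generated
representation, independent of $\pi$. By Fact \ref{fact:building} (iii), it has a
finite resolution by direct summands of $\cS(G/K)^r$ for some $K$ and $r$. So the
dimension is at most $r\dim(T\pi^\vee)^K$, which is bounded. This proves (i).

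For (ii), apply (i) to the diagonal subgroup $H$ of $G\times H$. Then $X=G$, with
$G$ acting on the right and $H$ on the left. The endomorphisms of $\cS(G)$
commuting with both actions are the left convolutions by elements of $\cZ(G,H)$.
Under $\pi\simeq\cS(G)\otimes_G\pi$, their action on $H_j(H,\pi\otimes\pi')$ is
the one induced from their action on $\pi$.
\end{proof}

Theorem \ref{thm:type} also locates test vectors, within a constant of the depth.

\begin{corollary}
There is a lattice $\Lambda\subset\lie g$ with the following property. Let
$d\ge0$ be an integer and $\pi$ an irreducible representation of depth at most
$d$. If $\Hom_H(\pi,\CC)\ne0$, then some $H$-invariant linear form is non-zero on
the vectors invariant under $\exp(\varpi^d\Lambda)$.
\end{corollary}

\begin{proof}
Take $n=\max(n_0,\lceil d/2\rceil)$. By Theorem \ref{thm:type}, the direct
summand $H_0(G,N_{n+k}\otimes\pi)$ of $H_0(H,\pi)$ is non-zero. By construction,
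$N_{n+k}$ is generated by functions $f$ on $Kx_0$ invariant under
$K'=\exp(t^{n+k}\Lambda')$, for a fixed $K$-stable lattice $\Lambda'$. Up to a
scalar, the class of $f\otimes v$ in $H_0(H,\pi)$ is that of
$\int_Kf(gx_0)g^{-1}v\,dg\in\pi^{K'}$. So $\pi^{K'}$ has non-zero image in
$H_0(H,\pi)$. Since $2(n+k)-d$ is bounded, the corollary follows.
\end{proof}

\end{document}
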